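\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SLN}{\mathsf{SL}^{\neq}}
\newcommand{\rall}{\mathsf{replaceAll}}
\newcommand{\rev}{\mathsf{reverse}}
\newcommand{\sqr}{\mathsf{sq}}
\newcommand{\Sq}{\mathsf{Sq}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\ASSERT}[1]{\textbf{assert}(#1)}
\newcommand{\sw}[3]{\langle #1\mid #2\rangle_{#3}}
\newcommand{\regmondec}{\textbf{RegMonDec}}
\newcommand{\reginvrel}{\textbf{RegInvRel}}
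\newcommand{\regdiseq}{\textbf{RegDiseq}}
\newcommand{\pumplift}{\textbf{PumpLift}}
\newcommand{\expspace}{\textsc{expspace}}
\newcommand{\tower}{\textsc{tower}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\mg}{mag}
\DeclareMathOperator{\val}{val}

\title{Path Feasibility of String-Manipulating Programs\\ with Complex Operations and Disequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen, Hague, Lin, R\"ummer and Wu proved that path feasibility of string-manipulating programs is decidable when every assertion is a recognisable relation and every operation has recognisable pre-images of regular languages. This excludes one of the most common assertions, the disequality $x\neq y$. The usual treatment of disequalities relies on length equalities, which are undecidable in the presence of $\rall$ with a variable replacement string.

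We extend their theorem to programs with any number of disequalities. The extension covers their entire language $\SL$, including nondeterministic two-way transducers and the general $\rall$, together with all polyregular functions. The complexity class does not change: the problem is \tower-complete, and it is \expspace-complete for the functional fragment. We also determine exactly which Presburger constraints on lengths can be added to $\SL$. They are the positive combinations of regular conditions and linear disequalities, and every other one causes undecidability. The decision procedure rests on a small model theorem, which we derive from an analytic result on the stability of disequalities under local replacements.
\end{abstract}

\section{Introduction}

Symbolic execution turns a path through a program into a sequence of assignments and assertions,
\begin{equation}\label{eq:prog}
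S ::= \quad y:=f(x_1,\ldots,x_r)\ \mid\ \ASSERT{g(x_1,\ldots,x_r)}\ \mid\ S;S .
\end{equation}
The \emph{path feasibility} problem asks whether some execution passes all the assertions. For programs over strings, Chen, Hague, Lin, R\"ummer and Wu~\cite{CHLRW19} proved decidability under two semantic conditions. Each $g$ must be a recognisable relation (\regmondec), and the pre-image of a regular language under each $f$ must be recognisable (\reginvrel). The second condition is generous. It holds for their language $\SL$, which has concatenation, reversal, nondeterministic two-way transducers, and $\rall$ with a variable replacement string.

The first condition is much more restrictive, since a recognisable relation cannot compare two strings. Suppose that we want to know whether a sanitiser $T$ can be applied before a template $t$ is filled in, instead of afterwards. We need to show that the path
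\[
\begin{array}{l}
y:=\rall_e(t,u);\quad z:=T(y);\\
t':=T(t);\quad u':=T(u);\quad z':=\rall_e(t',u');\quad \ASSERT{z\neq z'}
\end{array}
\]
is infeasible. Its last assertion is not recognisable.

Disequalities can be handled when the operations are weaker. Lin and Barcel\'o~\cite{LB16} allow them with concatenation and one-way transducers. They can also be expressed in the fragments with length constraints of \cite[Section~5.2]{CHLRW19} and \cite{ChainFree,CHH20}. The standard method is to guess a prefix of each string, assert that the two prefixes have the same length, and check that different symbols follow. This method is closed to $\SL$, because length constraints are undecidable together with the general $\rall$~\cite{CCHLW18}. Later work on the semantic conditions has added operations~\cite{CFH22} and relaxed the straight-line order~\cite{RCP}, but it still propagates only regular constraints. As far as we know, no decision procedure in the literature covers $\SL$ with even one disequality.

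Three questions therefore remain. \emph{Is $\SL$ decidable with disequalities? What do they cost? Which other comparisons between strings can be allowed?}

\smallskip\noindent\textbf{Contributions.}
Our main result (Theorem~\ref{thm:main}) extends the main theorem of~\cite{CHLRW19}. Assertions may be arbitrary positive Boolean combinations of recognisable relations and disequalities. The operations on which a disequality depends must satisfy one more semantic condition, \pumplift. For a program without disequalities this condition is empty, and the statement is that of~\cite{CHLRW19}. We then answer the three questions.
\begin{enumerate}
\item All operations of $\SL$ satisfy \pumplift. So does a squaring operation that brings in all polyregular functions~\cite{Boj18}. The resulting language, with unrestricted disequalities, is \tower-complete (Theorem~\ref{thm:sl}).
\item The functional fragment of \cite{CHLRW19} remains \expspace-complete when we add disequalities and deterministic two-way transducers (Theorem~\ref{thm:exp}).
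\item A Presburger relation on lengths can be added without losing decidability if and only if it is a positive combination of ultimately periodic conditions on single lengths and linear disequalities (Theorem~\ref{thm:dich}). Moreover, \reginvrel{} alone does not suffice for disequalities (Proposition~\ref{prop:need}).
\end{enumerate}

The proof shows that a minimal solution is short. A long value offers many independent ways to shorten it, and we carry all of them through the program at once. Each of them preserves the regular constraints. The difficulty is that each may also shift the two sides of a disequality against each other and make them equal. Theorem~\ref{thm:switch} says that among $n^{o(1)}$ such options, where $n$ is the length of the strings, some nonempty combination preserves every disequality.

One ingredient of that theorem, Lemma~\ref{lem:sep}, adapts the method of Burudgunte, Valiant and Wang~\cite{BVW26} for trace reconstruction. The induction over scales around the first mismatch, the use of an abrupt start to bound a Fourier transform from below, and the use of a linearity test in the style of~\cite{BLR} are their ideas. Their theorem concerns independent random deletions, whereas our replacements are adversarial, correlated and nested. We therefore use different statistics and give a complete proof.

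\section{Preliminaries}

\noindent\textbf{General notation.}
We write $[k]=\{1,\ldots,k\}$. Words are over a finite alphabet $\Sigma$, the empty word is $\varepsilon$, and $|w|$ is the length of $w$. We add fresh letters when convenient, and restrict the inputs to the original alphabet by regular assertions. A constant is an input restricted to one word.

\smallskip\noindent\textbf{Programs.}
Programs are given by~\eqref{eq:prog} and are in static single assignment form. An operation is a map $f:(\Sigma^*)^r\to2^{\Sigma^*}$, so it may be partial or nondeterministic. A \emph{solution} gives a word to each variable so that all assertions hold and $y\in f(\vec x)$ for each assignment $y:=f(\vec x)$. A program is \emph{feasible} if it has a solution.

A relation is \emph{recognisable} if it is a finite union of Cartesian products of regular languages. The condition \regmondec{} says that every assertion is effectively recognisable. The condition \reginvrel{} says that $\{\vec x: f(\vec x)\cap L\neq\emptyset\}$ is effectively recognisable for every operation $f$ and regular language $L$. Taking $L=\{y\}$ shows that $y\in f(\vec x)$ is then decidable.

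\begin{theorem}[{\cite[Theorem~3.5]{CHLRW19}}]\label{thm:old}
Under \regmondec{} and \reginvrel, path feasibility is decidable.
\end{theorem}

We will reuse the \emph{elimination step} of its proof. Suppose that $y:=f(\vec x)$, that $y$ is not an argument of any assignment, and that all assertions on $y$ are recognisable. Choose one product in each of these assertions, and let $L$ be the intersection of the resulting constraints on $y$. Then the assignment and these constraints can be replaced by the assertion that $\vec x$ lies in the pre-image of $L$.

\smallskip\noindent\textbf{Transducers and $\rall$.}
A \emph{two-way transducer} (2FT) is a nondeterministic finite automaton, with state set $Q$, that moves left and right on its input between two end markers. Each transition outputs a word. An accepting run starts on the left marker in the initial state and ends on the right marker in a final state. The transducer is \emph{deterministic} if at most one transition applies in each configuration, and none applies in an accepting one. An \emph{FFT} is a one-way transducer that has at most one output on each input.

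The function $\rall_e(x,y)$ replaces the successive leftmost longest matches of the regular expression $e$ in $x$ by $y$, where $e$ does not match $\varepsilon$. It equals $\rall_\flat(T_e(x),y)$ for a fresh letter $\flat$ and an FFT $T_e$ computable in exponential time \cite{CCHLW18,CHLRW19}. We always make this substitution.

\smallskip\noindent\textbf{Computational complexity.}
The class \tower{} contains the problems decidable in time bounded by a tower of exponentials whose height is an elementary function of the input size. Completeness for it refers to elementary reductions~\cite{Schmitz}.

\section{Weaker Semantic Conditions and a Small Model Theorem}\label{sec:main}

\subsection{Switch expressions}

We need a way to describe a word together with many optional changes to it.

\begin{definition}[Switch expressions]
An \emph{expression} over $[k]$ is a finite, possibly empty, concatenation of letters and switches. A \emph{switch} has the form $\sw{A}{B}{i}$, where $i\in[k]$ and $A,B$ are nonempty expressions. For $I\subseteq[k]$, the word $E(I)$ is obtained from $E$ by taking the right branch of each switch whose index is in $I$, and the left branch of every other switch. The \emph{default word} is $E^\circ=E(\emptyset)$. The \emph{depth} of $E$ is the maximal nesting of its switches. We call $E$ \emph{$\Lambda$-balanced} if $\Lambda^{-1}\le|A^\circ|/|B^\circ|\le\Lambda$ for every switch $\sw ABi$ in $E$, at any level.
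\end{definition}

An index may occur any number of times. If $E$ is nonempty, then so is every word $E(I)$.

\begin{example}
Let $E=\sw{aa}{a}{1}\,\sw{b\,\sw{a}{b}{1}}{b}{2}$. It has depth $2$ and is $2$-balanced. Its values are $E^\circ=aaba$, $E(\{1\})=abb$, $E(\{2\})=aab$ and $E(\{1,2\})=ab$.\qed
\end{example}

The following theorem is proved in Appendix~\ref{app}.

\begin{theorem}\label{thm:switch}
There is an absolute integer constant $C$ with the following property. Let $J,d,s\ge1$ and $n\ge2$ be integers, and let $\Lambda\ge1$. For $j\in[s]$, let $E_j$ and $F_j$ be $\Lambda$-balanced expressions over $[k]$ of depth at most $d$, such that $E_j^\circ$ and $F_j^\circ$ are distinct words of length at most $n$. If
\[
k\ \ge\ C^{J+d}\,s^2\,\Lambda^{4d}\,n^{2/J},
\]
then there is a nonempty $I\subseteq[k]$ such that $E_j(I)\neq F_j(I)$ for all $j\in[s]$.
\end{theorem}

To preserve regular constraints, the two branches of a switch should have the same image in a finite monoid. To obtain balance, they should also have comparable lengths. The next notion can express both requirements.

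\begin{definition}[Gauges]
Let $K\ge1$ be an integer and $N$ a function on the positive integers. A \emph{gauge with parameters $(K,N)$} is a pseudometric $\delta$ on $\Sigma^*$ that takes finitely many values, all in $[0,1]$, has $\delta(\varepsilon,w)=1$ for $w\ne\varepsilon$, and satisfies:
\begin{enumerate}
\item[(G1)] $\delta(\alpha_1\cdots\alpha_m,\ \beta_1\cdots\beta_m)\le K\max_i\delta(\alpha_i,\beta_i)$ for all $m\geq 1$ and all words $\alpha_i,\beta_i$;
\item[(G2)] for each $q\geq 1$, the set $\Sigma^*$ has a partition into at most $N(q)$ classes of diameter at most $1/q$.
\end{enumerate}
An expression is \emph{$(\delta,q)$-tight} if $\delta(A^\circ,B^\circ)\le1/q$ for every switch $\sw ABi$ in it, at any level.
\end{definition}

The maximum of two gauges with parameters $(K,N)$ and $(K',N')$ is a gauge with parameters $(\max(K,K'),\,N N')$.

\subsection{The conditions}

We relax \regmondec{} as follows.

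\begin{center}
\framebox{\parbox{0.92\textwidth}{\regdiseq: Every assertion is built with $\wedge$ and $\vee$ from effectively recognisable relations and disequalities $x\neq y$ between variables.}}
\end{center}

The new condition on an operation $f$ has two parts. The first says that an output much longer than the arguments can be shortened. The second says that small changes to the arguments can be followed by small changes to the output.

\begin{center}
\framebox{\parbox{0.92\textwidth}{\pumplift: There is an integer $c\ge1$, computable from $f$, such that the following hold for every tuple of words $\vec x=(x_1,\ldots,x_r)$.

\smallskip
(Pump) Let $y\in f(\vec x)$ and $m\ge1$, with $|y|>m\,(2+\max_i|x_i|)^c$. Then $y=y_0y_1\cdots y_my_{m+1}$, where $y_1,\ldots,y_m$ are nonempty and deleting any subset of these $m$ factors leaves a word in $f(\vec x)$.

\smallskip
(Lift) For every gauge $\delta$ there is a gauge $\delta'$ with the following property. Let $q\ge2$ and $y\in f(\vec x)$. Let $E_1,\ldots,E_r$ be $(\delta',q)$-tight expressions over $[k]$ of depth at most $d$, with $E_i^\circ=x_i$. Then there is a $(\delta,q)$-tight expression $F$ over $[k]$ of depth at most $cd$ such that $F^\circ=y$ and $F(I)\in f(E_1(I),\ldots,E_r(I))$ for all $I\subseteq[k]$. Parameters for $\delta'$ can be computed from $f$ and parameters for $\delta$ alone.}}
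\end{center}

Here a function $N$ is given by an algorithm. The decision procedure computes only with the parameters, and never with a gauge. Call a variable \emph{relevant} if it occurs in a disequality or, recursively, is an argument of the assignment to a relevant variable.

\begin{theorem}\label{thm:main}
Path feasibility is decidable for programs that satisfy \regdiseq{} and \reginvrel{}, and in which every assignment to a relevant variable uses an operation satisfying \pumplift.
\end{theorem}

\begin{proof}
We branch over the disjunctions in the assertions. We then remove the assignments to irrelevant variables, from last to first, by the elimination step. This leaves finitely many programs in which every operation satisfies \pumplift{} and every assertion is a regular constraint or a disequality. Fix one of them, with $s$ disequalities. By Theorem~\ref{thm:old} we may assume $s\ge1$.

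Regard an input as the result of an operation without arguments whose value is $\Sigma^*$. With $\max\emptyset=0$, this operation satisfies \pumplift: delete single letters in (Pump), and take $\delta'=\delta$ and $F=y$ in (Lift). The program now defines variables $x_1,\ldots,x_\ell$ in this order, by operations $f_1,\ldots,f_\ell$. Let $c$ be the largest of their constants. Let $\mu:\Sigma^*\to\mathcal M$ be a morphism into a finite monoid that recognises all the regular constraints.

\smallskip\noindent\emph{The bound.}
Put $K_\ell=1$ and $N_\ell(q)=1+q|\mathcal M|$. Given $(K_j,N_j)$, let $(K'_j,N'_j)$ be the parameters that (Lift) provides for $f_j$. Put $K_{j-1}=\max(K_j,K_j')$ and $N_{j-1}=N_jN'_j$. Finally, set
\[
D=(c+1)^\ell,\qquad J=12D,\qquad q=4DJ,\qquad N=\max_{j\in[\ell]}N_j(q).
\]
We claim that a feasible program has a solution in which all words have length at most
\begin{equation}\label{eq:bound}
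\bigl(4\,C^{13D}s^2(N+1)\bigr)^{2D}.
\end{equation}
This number is computable, and a candidate solution can be checked. So the claim proves the theorem.

Take a solution $(w_1,\ldots,w_\ell)$ for which $(|w_1|,\ldots,|w_\ell|)$ is lexicographically least. Let $B_j=2+\max_{i\le j}|w_i|$, so that $B_0=2$, and put
\[
B=B_\ell,\qquad n=B^2,\qquad k=\lceil C^{13D}s^2n^{3/J}\rceil,\qquad m=k(N+1).
\]

\smallskip\noindent\emph{The gauges.}
For $\alpha\neq\varepsilon$ let $\mg(\alpha)=\log_n\min(|\alpha|,n)\in[0,1]$. Define $\delta_\ell(\alpha,\beta)=|\mg(\alpha)-\mg(\beta)|$ if $\alpha$ and $\beta$ are nonempty and $\mu(\alpha)=\mu(\beta)$. Put $\delta_\ell(\varepsilon,\varepsilon)=0$, and let $\delta_\ell$ be $1$ in all other cases. This is a gauge with parameters $(K_\ell,N_\ell)$. For (G2), cut $[0,1]$ into $q$ equal intervals. For (G1), use that $\mu$ is a morphism and that $\min(\sum_ia_i,\,n)=\min(\sum_i\min(a_i,n),\,n)$ for all $a_i\geq 0$.

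Given $\delta_j$, let $\delta'_j$ be the gauge that (Lift) provides for $f_j$ and the values of its arguments in our solution. Put $\delta_{j-1}=\max(\delta_j,\delta'_j)$. Then $\delta_j$ has parameters $(K_j,N_j)$, and $\delta_i\ge\max(\delta_j,\delta_j')$ whenever $i<j$. The gauges depend on the solution, but their parameters do not.

\smallskip\noindent\emph{No value is long.}
We show that $|w_j|\le mB_{j-1}^c$ for every $j$. Suppose that this fails for $j$. Then (Pump) gives $m$ consecutive nonempty factors of $w_j$, any subset of which can be deleted. Split them into $k$ consecutive groups of $N+1$ factors. Let $z_1\cdots z_{N+1}$ be the $i$th group. By (G2) there are $1\le a<b\le N+1$ with $\delta_j(z_1\cdots z_a,\,z_1\cdots z_b)\le1/q$. Replace the group by
\[
\sw{z_1\cdots z_b}{z_1\cdots z_a}{i}\ z_{b+1}\cdots z_{N+1}.
\]
Doing so for all groups turns $w_j$ into a $(\delta_j,q)$-tight expression $E_j$ of depth $1$. We have $E_j^\circ=w_j$, and $|E_j(I)|<|w_j|$ for all $I\neq\emptyset$.

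For $i<j$ let $E_i=w_i$. For $i=j+1,\ldots,\ell$ in turn, (Lift) gives a $(\delta_i,q)$-tight expression $E_i$ with $E_i^\circ=w_i$. All depths are at most $c^\ell\le D$. For every $I$, the words $E_1(I),\ldots,E_\ell(I)$ satisfy all assignments.

All these expressions are $(\delta_\ell,q)$-tight. By structural induction, $\mu(E_i(I))=\mu(w_i)$, so the regular constraints hold for every $I$.

The expressions are also balanced. Each nonempty $w_i$ has $\mg(w_i)\le1/2$. The left default word of a switch is a factor of the default word of the enclosing branch or expression, and the right default word exceeds it in $\mg$ by at most $1/q$. So the default words of all branches have $\mg\le1/2+D/q<1$, and the truncation at $n$ is never active. Hence every $E_i$ is $\Lambda$-balanced for $\Lambda=n^{1/q}$.

Since $\Lambda^{4D}=n^{1/J}$, Theorem~\ref{thm:switch} applies with $d=D$. It gives a nonempty $I$ for which all disequalities hold. Then $(E_1(I),\ldots,E_\ell(I))$ is a solution with a lexicographically smaller vector of lengths, a contradiction.

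\smallskip\noindent\emph{Conclusion.}
We have shown that $B_j\le2mB_{j-1}^c$, so $B_j\le(2m)^{(c+1)^j}$ by induction. Therefore
\[
B\le(2m)^D\le\bigl(4C^{13D}s^2(N+1)\bigr)^D\,B^{6D/J}.
\]
Since $6D/J=1/2$, the number $B$ is at most~\eqref{eq:bound}.
\end{proof}

\section{A Language That Meets the Conditions}\label{sec:sl}

Fix two letters $\$$ and $\#$. For words $x,y$ and letters $a_1,\ldots,a_m$, put
\[
\sqr_{x,y}(a_1\cdots a_m)=\prod_{i=1}^m\bigl(x\,a_1\cdots a_i\,\$\,a_{i+1}\cdots a_m\,y\,\#\bigr),\qquad \sqr=\sqr_{\varepsilon,\varepsilon}.
\]
The language $\SLN$ is given by
\[
\begin{array}{rl}
S::= & z:=x\circ y\ \mid\ z:=\rall_e(x,y)\ \mid\ y:=\rev(x)\ \mid\ y:=T(x)\ \mid\ y:=\sqr(x)\\
\mid & \ASSERT{\varphi}\ \mid\ S;S,
\end{array}
\]
where $\circ$ is concatenation, $T$ is a 2FT, and $\varphi$ is a positive Boolean combination of disequalities and recognisable relations given by automata. Without $\sqr$ and disequalities, this is the language $\SL$ of~\cite{CHLRW19}.

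The polyregular functions are the compositions of sequential functions, iterated reversal and a squaring function~\cite{Boj18}. The first two are computed by 2FTs, and the third by $\sqr$ followed by a 2FT. So $\SLN$ expresses all polyregular functions.

\begin{theorem}\label{thm:sl}
Path feasibility for $\SLN$ is decidable and \tower-complete.
\end{theorem}

The condition \reginvrel{} holds for $\SL$ by~\cite[Section~4]{CHLRW19}. It holds for $\sqr$ because $\sqr$ is polyregular, and pre-images of regular languages under polyregular functions are effectively regular~\cite{Boj18}. We check the new condition. Reversal is a deterministic 2FT and needs no separate treatment.

\begin{proposition}\label{prop:ops}
The operations of $\SLN$ satisfy \pumplift. If $\delta$ has parameters $(K,N)$, then $\delta'$ has the following parameters.
\[
\begin{array}{l|l|l}
\text{operation}&K'&N'(q)\\\hline
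\circ&K&N(q)\\
\rall_\flat&K&N(q)^2\\
\text{2FT}&K&1+2^{4|Q|^2N(q)}\\
\sqr&K(K+1)&t^{1+t^2},\ \text{where } t=N((2K+1)q)
\end{array}
\]
For a 2FT the constant $c$ is logarithmic in its size. For the other operations $c=2$.
\end{proposition}

\begin{proof}
For $\circ$, $\rall_\flat$ and $\sqr$, the output has length at most $(2+\max_i|x_i|)^2$, so (Pump) is vacuous.

We build expressions from the inside out, with the following convention. Suppose that two expressions have default words at distance at most $1/q<1$. If one of them is empty, then both are, and we omit the switch that would join them.

\smallskip\noindent\emph{Concatenation.} Take $\delta'=\delta$ and $F=E_1E_2$.

\smallskip\noindent\emph{The function $\rall_\flat$.}
Let $\phi$ be the morphism that maps $\flat$ to $x_2$ and fixes the other letters. Put
\[
\delta'(\alpha,\beta)=\max\bigl(\delta(\alpha,\beta),\ \delta(\phi(\alpha),\phi(\beta))\bigr).
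\]
This is a gauge with parameters $(K,N^2)$. Obtain $F$ by substituting $E_2$ for every $\flat$ in $E_1$. Its depth is at most $2d$. A switch of $F$ either is a switch of $E_2$, or has default words $\phi(A^\circ)$ and $\phi(B^\circ)$ for a switch $\sw ABi$ of $E_1$. So $F$ is $(\delta,q)$-tight.

\smallskip\noindent\emph{Two-way transducers.}
Let $o\ge1$ bound the output length of a transition, and choose $c$ with $2^{c-1}\ge o|Q|$. If $|y|>m(2+|x|)^c$, then a run on $x$ with output $y$ has more than $m|Q|(|x|+2)$ transitions with nonempty output. Some configuration is the source of $m+1$ of them. The $m$ loops between these visits have nonempty outputs and can be deleted independently. This proves (Pump).

For (Lift) we use crossing behaviours, as in~\cite{Shep}. A \emph{traversal} of a nonempty word $\alpha$ is a piece of a run that starts on the first or last letter of $\alpha$ and stops when the head first leaves $\alpha$. Its \emph{type} records the state and the side at entry and at exit, so there are $4|Q|^2$ types. Let $\Out_\tau(\alpha)$ be the set of outputs of traversals of type $\tau$. A traversal of a product of nonempty words splits into a sequence of traversals of the factors. Whether such a sequence fits together depends only on which factors it visits and with which types.

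For nonempty $\alpha$ and $\beta$, let $\delta'(\alpha,\beta)$ be the maximum over $\tau$ of the Hausdorff distance, with respect to $\delta$, between $\Out_\tau(\alpha)$ and $\Out_\tau(\beta)$. Here the empty set is at distance $1$ from every nonempty set. Put $\varepsilon$ at distance $1$ from all other words. All suprema and infima are attained, because $\delta$ takes finitely many values.

To check (G1), let $\theta=\max_i\delta'(\alpha_i,\beta_i)$. We may assume $\theta<1$, and then discard the empty factors, which occur at the same places on both sides. Split a traversal of $\alpha_1\cdots\alpha_m$. Replace each traversal of an $\alpha_i$ by a traversal of $\beta_i$ of the same type whose output is within $\theta$. The total output moves by at most $K\theta$. The converse direction is symmetric. For (G2), classify a nonempty $\alpha$ by recording, for each $\tau$, which of the $N(q)$ classes meet $\Out_\tau(\alpha)$.

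Now let $E$ be nonempty and $(\delta',q)$-tight, and let $z\in\Out_\tau(E^\circ)$. We construct a $(\delta,q)$-tight expression $G$, no deeper than $E$, with $G^\circ=z$ and $G(I)\in\Out_\tau(E(I))$ for all $I$. We use induction on $E$.
\begin{itemize}
\item If $E$ is a letter, take $G=z$.
\item If $E$ is a concatenation of two nonempty expressions, split the traversal, apply the induction hypothesis to each piece, and concatenate the results.
\item If $E=\sw ABi$, choose $z'\in\Out_\tau(B^\circ)$ with $\delta(z,z')\le1/q$. Let $G_A$ and $G_B$ be the expressions for $(A,z)$ and $(B,z')$, and take $G=\sw{G_A}{G_B}{i}$.
\end{itemize}
An accepting run on a nonempty input consists of traversals of the whole input and transitions on the end markers. Applying the construction to each of these traversals gives $F$. If the input is empty, take $F=y$.

\smallskip\noindent\emph{Squaring.}
Put
\[
\delta'(\alpha,\beta)=\max\Bigl(\delta(\alpha,\beta),\ \max_{x,y\in\Sigma^*}\delta\bigl(\sqr_{x,y}(\alpha),\sqr_{x,y}(\beta)\bigr)\Bigr).
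\]
For (G1), let $\theta=\max_i\delta'(\alpha_i,\beta_i)$ and use the identity
\begin{equation}\label{eq:sq}
\sqr_{x,y}(\alpha_1\cdots\alpha_m)=\prod_{i=1}^m\sqr_{x\alpha_1\cdots\alpha_{i-1},\ \alpha_{i+1}\cdots\alpha_my}(\alpha_i).
\end{equation}
Changing the argument $\alpha_i$ to $\beta_i$ moves the $i$th factor by at most $\theta$. Changing every $\alpha_j$ in its subscripts to $\beta_j$ moves it by at most a further $K\theta$. So the product moves by at most $K(K+1)\theta$.

For (G2), take $t$ classes of $\delta$-diameter at most $\theta=1/((2K+1)q)$, with one representative each. Classify $\alpha$ by its own class and by the classes of $\sqr_{x,y}(\alpha)$ for all representatives $x,y$. Replacing arbitrary $x$ and $y$ by their representatives moves $\sqr_{x,y}(\alpha)$ by at most $K\theta$. So two words classified alike are at $\delta'$-distance at most $(2K+1)\theta=1/q$.

For expressions $X,E,Y$, define $\Sq(X,E,Y)$ by recursion on $E$:
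\begin{align*}
\Sq(X,\varepsilon,Y)&=\varepsilon, & \Sq(X,EE',Y)&=\Sq(X,E,E'Y)\ \Sq(XE,E',Y),\\
\Sq(X,a,Y)&=X\,a\,\$\,Y\,\#, & \Sq(X,\sw ABi,Y)&=\sw{\Sq(X,A,Y)}{\Sq(X,B,Y)}{i}.
\end{align*}
By~\eqref{eq:sq}, its value at $I$ is $\sqr_{X(I),Y(I)}(E(I))$. Take $F=\Sq(\varepsilon,E_1,\varepsilon)$. Every context $X$ or $Y$ in the recursion is a concatenation of subexpressions of $E_1$, so $F$ has depth at most $2d$. A switch of $F$ either is a switch of $E_1$, or has default words $\sqr_{X^\circ,Y^\circ}(A^\circ)$ and $\sqr_{X^\circ,Y^\circ}(B^\circ)$ for a switch $\sw ABi$ of $E_1$. So $F$ is $(\delta,q)$-tight.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sl}]
All operations satisfy \pumplift, so the bound~\eqref{eq:bound} applies without any elimination steps. By Proposition~\ref{prop:ops}, each $K_j$ is at most doubly exponential in $\ell$, and $N_{j-1}(q)$ is bounded by a fixed elementary function of $|S|$ and $N_j((2K_j+1)q)$. Hence~\eqref{eq:bound} is at most a tower of height $O(|S|)$, and exhaustive search is a \tower{} algorithm.

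The lower bound is due to~\cite[Appendix~A]{CHLRW19} and uses no disequalities. That reduction is uniform in $h$, and it encodes tilings of corridors of $h$-fold exponential width with $h+1$ transducers.
\end{proof}

\begin{corollary}\label{cor:poly}
Path feasibility remains decidable for $\SLN$ with assertions $P\neq0$, where $P$ is any integer polynomial in the lengths and letter counts of variables.
\end{corollary}

\begin{proof}
Transducers turn lengths and letter counts into words in $a^*$. On such words, $\circ$ adds lengths and $\rall_a$ multiplies them, as in~\cite{CCHLW18}. Write $P=P_1-P_2$ with coefficients in $\Nat$, compute $a^{P_1}$ and $a^{P_2}$, and assert that they differ.
\end{proof}

\begin{corollary}
For $\SLN$ programs with a designated output variable, it is decidable whether two programs can give different outputs on a common input. For given $t$, it is also decidable whether a program has more than $t$ outputs on some input.
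\end{corollary}

\begin{proof}
Run the two programs, or $t+1$ copies of the one program, on shared inputs. Assert that the outputs are pairwise distinct.
\end{proof}

For example, functionality is decidable for arbitrary compositions of nondeterministic two-way transducers and polyregular functions. The special case of deterministic programs and a single disequality contains the equivalence problem for polyregular functions, stated as Problem~1.1 in~\cite{BFS26}.

\section{An Elementary Fragment}\label{sec:exp}

The fragment of $\SL$ in which all transducers are FFTs is \expspace-complete~\cite[Theorem~5.1]{CHLRW19}. This bound survives the addition of disequalities.

\begin{theorem}\label{thm:exp}
Path feasibility is \expspace-complete for $\SLN$ programs whose operations are $\circ$, $\rall_e$, $\rev$, FFTs and deterministic 2FTs. Every feasible program of this kind has a solution of at most doubly exponential length.
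\end{theorem}

\begin{proof}
Hardness is inherited from~\cite{CHLRW19}. For the upper bound, guess the disjuncts of the assertions, so that only regular constraints and $s$ disequalities remain. Add a disequality between two constants if $s=0$. We use the notation of the proof of Theorem~\ref{thm:main}. The number $\ell$ is linear in $|S|$. The transducers and the monoid $\mathcal M$ have at most exponential size. So $c$ is polynomial, and $D$ and $q$ are exponential.

\smallskip\noindent\emph{Short solutions.}
Remove from each FFT the states that lie on no accepting run. Then every set $\Out_\tau(\alpha)$ has at most one element. For a deterministic 2FT this is immediate. For an FFT, two different elements would extend to two different outputs on one input. The classification in Proposition~\ref{prop:ops} therefore gives the better bound
\[
N'(q)\le1+(N(q)+1)^{4|Q|^2}.
\]
Each of the $\ell$ steps now multiplies $\log N_j(q)$ by at most an exponential factor. Hence $\log N$ is exponential, and the bound~\eqref{eq:bound}, which we call $n_0$, is doubly exponential.

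\smallskip\noindent\emph{Fingerprints.}
We cannot store such a solution, so we use fingerprints as in~\cite{KR}. Read a word $w$ as a number $\val(w)$ in base $b=|\Sigma|+1$, with nonzero digits. This map is injective. In a short solution, the product of $\val(x)-\val(y)$ over all disequalities $x\ne y$ is a nonzero integer with at most $sn_0\log_2b$ prime factors. So some prime $p$ with exponentially many bits does not divide it. Guess $p$ and put
\[
h_\ell(w)=\bigl(\mu(w),\ \val(w)\bmod p,\ b^{|w|}\bmod p\bigr).
\]
Guess values of $h_\ell$ for all variables, and check that they imply the assertions. It remains to decide whether there are words that satisfy the assignments and have these values.

\smallskip\noindent\emph{Backward propagation.}
Call a morphism from $\Sigma^*$ onto a finite monoid a \emph{summary} if its values have codes of exponential length, and the identity, the images of letters and products can be computed in exponential time. The map $h_\ell$ is a summary. To verify that a code is the value of some word, we guess the word letter by letter, in exponential space. We verify this for every code that we guess.

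For $j=\ell,\ldots,1$ we hold a summary $h_j$ and guessed $h_j$-values of $x_1,\ldots,x_j$. We refine $h_j$ to a summary $h_{j-1}$ as follows.
\begin{itemize}
\item If $x_j$ is an input or a concatenation, let $h_{j-1}=h_j$.
\item If $x_j:=\rall_\flat(x,y)$, let $h_{j-1}=(h_j,h')$. The morphism $h'$ maps $\flat$ to the guessed value of $y$, and agrees with $h_j$ on the other letters.
\item If $x_j:=T(x)$, let $h_{j-1}(\alpha)$ record $h_j(\alpha)$, whether $\alpha$ is empty, and for nonempty $\alpha$ the sets $h_j(\Out_\tau(\alpha))$. To compute an entry for a product, find a simple path through the traversals of the two factors and multiply along it. Any such path will do, since the output is unique.
\end{itemize}
Then we guess $h_{j-1}$-values of $x_1,\ldots,x_{j-1}$ that refine their $h_j$-values. If $x_j$ is not an input, these values determine whether its operation is defined, and the $h_j$-value of the result. We check that this is the guessed value of $x_j$.

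A solution with the chosen $h_\ell$-values provides successful guesses. Conversely, if all checks succeed, induction on $j$ gives words for $x_1,\ldots,x_j$ that satisfy their assignments and have the guessed $h_j$-values. Each step multiplies the code length by at most an exponential factor. A product for $h_{j-1}$ takes at most exponentially many products for $h_j$, plus exponential overhead. As $\ell$ is linear, all resources stay singly exponential. Savitch's theorem removes the nondeterminism.
\end{proof}

\section{The Limits of Decidability}\label{sec:limits}

\subsection{Length assertions}

Arbitrary length constraints are undecidable with $\rall$~\cite{CCHLW18}. We now locate the boundary exactly. A \emph{basic condition} on $u\in\Nat^m$ has the form $u_i\in U$, with $U\subseteq\Nat$ ultimately periodic, or the form $a\cdot u\neq b$, with $a\in\Int^m$ and $b\in\Int$.

\begin{theorem}\label{thm:dich}
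Let $R\subseteq\Nat^m$ be Presburger definable. If $R$ is a positive Boolean combination of basic conditions, then path feasibility is decidable for $\SLN$ with assertions $R(|x_1|,\ldots,|x_m|)$. Otherwise it is undecidable, even with one such assertion, regular constraints, and only the operations $\circ$ and $\rall_a$.
\end{theorem}

\begin{proof}
The first part follows from Corollary~\ref{cor:poly}. Suppose that $R$ is not such a combination.

\smallskip\noindent\emph{Two points.}
Work in an $\aleph_1$-saturated elementary extension of $(\Int,+,<)$. There are nonnegative points $v\in R$ and $u\notin R$ such that $u$ satisfies every basic condition that $v$ satisfies. Otherwise, by saturation, each $v\in R$ would satisfy a finite conjunction of basic conditions that implies $R$. By saturation again, finitely many of these conjunctions would cover $R$.

Call the ordinary integers \emph{finite}. The points $u$ and $v$ have the same residues modulo every positive integer, and they have the same finite coordinates. If an integer affine form has a finite value at $u$, then it has the same value at $v$.

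By quantifier elimination, $R$ is defined by a Boolean condition on the residues modulo some $g$ and on the signs, in $\{-,0,+\}$, of finitely many integer affine forms $f_j$. Include the coordinates among these forms, and let $\hat f_j$ be the linear part of $f_j$. By elementarity, there is $v'\in\Nat^m$ with $v'\equiv v\pmod g$ and with $f_j(v')=f_j(v)$ whenever $f_j(v)$ is finite. Likewise there are $e_0,e_1\in\Int^m$ at which all $\hat f_j$ have the same signs as at $v-v'$ and at $u-v'$, respectively.

Thus $\hat f_j(e_0)$ is zero if $f_j(v)$ is finite, and has the sign of $f_j(v)$ otherwise. The same holds for $e_1$ and $u$. In particular, $e_0$ and $e_1$ are nonnegative and have the same support, and $\hat f_j(e_1)=0$ implies $\hat f_j(e_0)=0$.

\smallskip\noindent\emph{A ray that leaves $R$.}
For $\theta\in[0,1]$ put $e_\theta=(1-\theta)e_0+\theta e_1$. Let $\sigma_j(\theta)$ be the sign of $\hat f_j(e_\theta)$ if this is nonzero, and the sign of $f_j(v')$ otherwise. Call $\theta$ \emph{good} if the signs $\sigma(\theta)$ and the residues of $v'$ satisfy the condition defining $R$. The vectors $\sigma(0)$ and $\sigma(1)$ are the signs at $v$ and at $u$. So $0$ is good and $1$ is not.

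The function $\sigma$ is piecewise constant, with finitely many rational breakpoints, and it is constant near $1$. Let $\theta$ be the supremum of the good points. It is rational and less than $1$, and the points just to its right are not good. If $\theta$ is good, put $o=0$. Otherwise the points just to its left are good, and we put $o=-1$.

Let $e,z\in g\Int^m$ be positive multiples of $e_\theta$ and of $e_1-e_0$. Take $z$ so large that $|\hat f_j(z)|>|f_j(v')|$ whenever $\hat f_j(z)\ne0$. Let $K$ be a large integer. For integers $r\ge0$ and $t\ge K(r+1)$, consider
\[
\pi(t,r)=v'+te+(2r+o)z .
\]
The signs of the $f_j$ at this point are given by $\sigma$ just to the left of $\theta$, at $\theta$, or just to the right of $\theta$, according to whether $2r+o$ is negative, zero or positive. Hence $\pi(t,r)\in R$ if and only if $r=0$.

\smallskip\noindent\emph{The reduction.}
It is undecidable whether an equation $P_1=P_2$ between polynomials with coefficients in $\Nat$ has a solution in $\Nat$~\cite{Mat}. Put $A=P_1^2+P_2^2$ and $B=2P_1P_2$, so that $A-B=(P_1-P_2)^2$. Then
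\[
\pi\bigl(K(A+B+1),\,A-B\bigr)\in R\iff P_1=P_2 .
\]
The support of $z$ is contained in that of $e$. So, for large $K$, each coordinate of this point is a polynomial with coefficients in $\Nat$. A program with inputs in $a^*$ computes words of these lengths, as in Corollary~\ref{cor:poly}, and then asserts $R$.
\end{proof}

None of the relations $=$, $\le$ and $<$ is a positive combination of basic conditions. Indeed, a conjunction of basic conditions that holds at infinitely many points $(t,t)$, or at infinitely many points $(t,t+1)$, also holds at a point whose first coordinate is the larger one. On words in $a^*$, the prefix, suffix, substring and lexicographic orders all compare lengths. So each of these four predicates, each of their negations, and equality make $\SL$ undecidable. Among the five predicates and their negations, only disequality can be allowed.

\subsection{Operations}

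\begin{proposition}\label{prop:need}
There are two fixed functions that satisfy \reginvrel{} and whose addition to $\SLN$ makes path feasibility undecidable, even with one disequality.
\end{proposition}

\begin{proof}
Consider a word $w=w_1\#\cdots w_m\#$ with all $w_i\in\{a,b\}^*$. Count the ways of picking one position in every $w_i$. Let $W_+(w)$ count those that pick an even number of $b$'s, and let $W_-(w)$ count the others. Then
\[
W_+(w)-W_-(w)=\prod_{i=1}^m\bigl(|w_i|_a-|w_i|_b\bigr),
\]
where $|w_i|_a$ is the number of $a$'s in $w_i$. Put $W_\pm=0$ on all other words. Both functions count the accepting runs of a finite automaton. Whether $a^t$ belongs to a given regular language depends only on the image of $t$ in a finite quotient of the semiring $\Nat$. A finite automaton can count runs in this quotient. So the functions $f_\pm(w)=a^{W_\pm(w)}$ satisfy \reginvrel.

Take $A$ and $B$ as in the previous proof. From $\sqr(a^A)$, a transducer produces the product of the blocks $a^i\flat\#$ for $i=A-1,\ldots,0$. Let $w$ be the result of replacing every $\flat$ by $b^B$. Then $f_+(w)\neq f_-(w)$ holds exactly when $\prod_{0\le i<A}(i-B)\ne0$. This means $B\ge A$, that is, $P_1=P_2$.
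\end{proof}

An integer weight that is nonzero exactly on the desired inputs is also used in the undecidability proof of~\cite{XS26}.

\section{Conclusion}

The decidability theorem of~\cite{CHLRW19} extends to disequalities. This requires no restriction on the language $\SL$, and it leaves unchanged the complexity classes of $\SL$ and of its functional fragment. For Presburger assertions on lengths, no further extension is possible. Some condition beyond \reginvrel{} is needed, although we do not claim that \pumplift{} is the weakest one. We do not know whether Theorem~\ref{thm:switch} holds with a bound independent of $n$ and $\Lambda$. Our procedures have large constants and have not been implemented.

\appendix

\section{Proof of Theorem~\ref{thm:switch}}\label{app}

We first separate two words by a statistic that depends smoothly on the distances between a few positions. We then show that such a statistic, evaluated on $E(I)$, has very small finite differences of high order in $I$.

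\subsection{A separating statistic}

A \emph{rate} is a complex number $\lambda$ with $\Re\lambda>0$. Its \emph{slope} is $|\lambda|/\Re\lambda$. A \emph{pattern} $P$ is a finite rooted tree in which each node $z$ carries a letter $a_z$. Each node $z$ other than the root also carries a rate $\lambda_z$ and a relation ${\prec_z}\in\{<,\le\}$, and we write $z^\uparrow$ for its parent.

An \emph{embedding} of $P$ in a word $w$ maps each node $z$ to a position $\pi(z)$ of $w$ carrying the letter $a_z$, so that $\pi(z)\prec_z\pi(z^\uparrow)$ for all $z$ other than the root. For $t\in\Int$ and a rate $\sigma$, put
\[
P_w(t)=\sum_{\pi:\ \pi(\mathrm{root})=t}\ \ \prod_{z\neq\mathrm{root}}e^{-\lambda_z(\pi(z^\uparrow)-\pi(z))},
\qquad
H_{P,\sigma}(w)=\sum_te^{-\sigma t}P_w(t).
\]
The value $P_w(t)$ depends only on the positions of $w$ up to $t$. If $P$ has $m$ nodes, then $\sum_t|P_w(t)|\le|w|^m$. Conjugating all rates of $P$ conjugates $P_w$.

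\begin{lemma}\label{lem:sep}
There is an absolute constant $C_1$ with the following property. Let $n\ge2$ and $J\ge1$, and let $u\ne v$ be words of length at most $n$. Then there are a pattern $P$ with at most $4^J$ nodes and a rate $\sigma$ such that
\[
|H_{P,\sigma}(u)-H_{P,\sigma}(v)|\ge n^{-C_1^J},
\]
and such that $\sigma$ and all rates of $P$ have slope at most $22\,n^{1/J}$.
\end{lemma}

\begin{proof}
The scheme of this proof is adapted from~\cite{BVW26}. Let $t_0\le n$ be the first position at which $u$ and $v$ differ, where the end of a word counts as a difference. We may assume that $u$ has a letter $a$ there. For a pattern $P$, write
\[
p_w(t)=P_w(t_0+t),\qquad h=p_u-p_v,\qquad \hat h(\sigma)=\sum_{t\ge0}h(t)e^{-\sigma t}.
\]
Note that $h(t)=0$ for $t<0$. Put
\[
M=\lceil n^{1/J}\rceil\in[2,n],\qquad A=40000,\qquad \rho_j=2M^{-j},\qquad L_j=(72A)^j\cdot4\ln n .
\]
We prove the following by induction on $j$.

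\begin{quote}
$(*)_j$\quad There are a pattern with at most $4^j$ nodes, whose rates have slope at most $M+6$, and a rate $\sigma$ with $\Re\sigma=\rho_j$ and $|\Im\sigma|\le21\rho_j$, such that $|\hat h(\sigma)|\ge e^{-L_j}$.
\end{quote}

This suffices. Indeed, $\rho_Jt_0\le2$, so $(*)_J$ gives
$|H_{P,\sigma}(u)-H_{P,\sigma}(v)|=e^{-\rho_Jt_0}|\hat h(\sigma)|\ge e^{-2-L_J}$.

For $j=0$, take a single node with letter $a$, and $\sigma=2$. Then $h(0)=1$ and $|h|\le1$, so $|\hat h(2)|\ge1-1/(e^2-1)>1/2$.

Now let $P$ and $\sigma$ witness $(*)_j$. Write $\rho=\rho_j$, $\rho'=\rho/M$ and $L=L_j$. We have
\[
\sum_t\bigl(|p_u(t)|+|p_v(t)|\bigr)\le2n^{4^j}\le e^L,\qquad e^L\ge\max(16,\,2M+5).
\]
Put
\[
\tau=e^{-AL},\qquad R=\sqrt{6AL},\qquad b=\rho'/R,\qquad \gamma(t)=e^{-b^2t^2/2},
\]
so that $\tau^6=e^{-R^2}$. Define the finite sums
\[
U(\xi)=\sum_tp_u(t)\gamma(t)e^{-\im\xi t},\quad
V(\xi)=\sum_tp_v(t)\gamma(t)e^{-\im\xi t},\quad
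Z(\zeta)=\sum_{t\ge0}h(t)\gamma(t)e^{-\zeta t}.
\]
For real $\xi$ we have $Z(\im\xi)=U(\xi)-V(\xi)$ and $|U(\xi)|\le e^L$. Also $|Z(\zeta)|\le e^L$ for $\Re\zeta\ge0$. Below, $Y,Y_1,Y_2,\ldots$ are independent standard normal variables.

\smallskip\noindent\emph{Step 1: $Z$ is not small near $\sigma$.}
Completing the square gives
\[
\Ex\bigl[Z(\sigma+bY)\,\mathbf 1_{|Y|\le R}\bigr]=\sum_{t\ge0}h(t)e^{-\sigma t}\,\Pr[\,|Y-bt|\le R\,].
\]
If $bt\le R/2$, then $\Pr[\,|Y-bt|>R\,]\le2e^{-R^2/8}$. If $bt>R/2$, then $|e^{-\sigma t}|\le e^{-MR^2/2}\le e^{-R^2}$. So the expectation differs from $\hat h(\sigma)$ by at most $2e^{L-R^2/8}\le e^{-L}/2$. Since $bR=\rho'\le\rho/2$, there is a point $\zeta$ with
\[
\rho/2\le\Re\zeta\le3\rho/2,\qquad|\Im\zeta|\le21\rho,\qquad|Z(\zeta)|\ge e^{-2L}.
\]

\smallskip\noindent\emph{Step 2: $U$ and $V$ differ at most frequencies.}
The function $Z$ is entire and is bounded on the right half-plane. Poisson's inequality for the subharmonic function $\ln|Z|$ gives
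\[
\int_{-\infty}^{\infty}\bigl(L-\ln|Z(\im\xi)|\bigr)\,\frac{\Re\zeta}{\pi|\zeta-\im\xi|^2}\,d\xi\ \le\ L-\ln|Z(\zeta)|\ \le\ 3L .
\]
The integrand is nonnegative, and the kernel is at least $1/(3100\rho)$ for $|\xi|\le\rho$. Let
\[
G=\{\xi\in[-\rho,\rho]:\ |U(\xi)-V(\xi)|\ge\tau\}.
\]
Then $[-\rho,\rho]\setminus G$ has measure at most $9300\rho/A<\rho/4$. It follows that every $x\in[-\rho,\rho]$ is a difference of two points of $G$. Indeed, $[-\rho,\rho]\cap[x-\rho,x+\rho]$ has length at least $\rho$, so it contains a point of $G\cap(x+G)$.

\smallskip\noindent\emph{Step 3: a product of low total frequency detects the difference.}
A \emph{test} is a list of $r\in\{2,3,4\}$ frequencies $\xi_\nu\in[-\rho,\rho]$ with signs $\epsilon_\nu\in\{+,-\}$, such that $|\sum_\nu\epsilon_\nu\xi_\nu|\le\rho'$. Write $U^+=U$ and $U^-=\overline U$, and similarly for other functions. We claim that some test satisfies
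\begin{equation}\label{eq:test}
\Bigl|\prod_\nu U^{\epsilon_\nu}(\xi_\nu)-\prod_\nu V^{\epsilon_\nu}(\xi_\nu)\Bigr|\ge\tau^6 .
\end{equation}
Suppose not. For $\xi\in G$, one of $|U(\xi)|$ and $|V(\xi)|$ is at least $\tau/2$. The test $(\xi,+),(\xi,-)$ shows that their squares differ by less than $\tau^6$. So $|U(\xi)|\ge\tau/4$, and we can define $\psi=V/U$ on $G$. Every test with frequencies in $G$ then satisfies
\[
\Bigl|\prod_\nu\psi^{\epsilon_\nu}(\xi_\nu)-1\Bigr|\le\theta,\qquad\text{where }\theta=256\tau^2<1/2.
\]
Fix $\xi\in G$. For $l=0,\ldots,M$, write $l\xi/M=\alpha_l-\beta_l$ with $\alpha_l,\beta_l\in G$, and put $\phi_l=\psi(\alpha_l)\overline{\psi(\beta_l)}$. Each of the $M+2$ numbers
\[
\phi_0,\quad\phi_1\overline{\phi_0},\quad\ldots,\quad\phi_M\overline{\phi_{M-1}},\quad\psi(\xi)\overline{\phi_M}
\]
comes from a test. So each is within $\theta$ of $1$, and has argument at most $2\theta$ in absolute value. Their product is $\psi(\xi)\prod_l|\phi_l|^2$. Hence $|\arg\psi(\xi)|\le2(M+2)\theta$. The test $(\xi,+),(\xi,-)$ also gives $\bigl||\psi(\xi)|-1\bigr|\le\theta$. Therefore
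\[
\tau\le|U(\xi)|\,|\psi(\xi)-1|\le e^L(2M+5)\theta\le e^{4L}\tau^2<\tau,
\]
a contradiction.

\smallskip\noindent\emph{Step 4: the product yields a pattern.}
Fix a test that satisfies~\eqref{eq:test}, and put $\omega_\nu=\epsilon_\nu\xi_\nu$. The two products in~\eqref{eq:test} are the values at $w=u$ and $w=v$ of
\[
\sum_{t_1,\ldots,t_r}\ \prod_{\nu=1}^rp_w^{\epsilon_\nu}(t_\nu)\,\gamma(t_\nu)\,e^{-\im\omega_\nu t_\nu}.
\]
Split this sum according to the least index $o$ at which $t_o$ is maximal. For some $o$, the parts for $u$ and $v$ have a difference $\Delta$ with $|\Delta|\ge e^{-R^2}/4$.

For every real $x$, the characteristic function of the normal distribution gives
\[
\gamma(t)=e^{x^2/2}\,\Ex\bigl[e^{\im xY}e^{(x+\im Y)bt}\bigr].
\]
Apply this to each $\gamma(t_\nu)$, using $Y_\nu$, with $x_\nu=R$ for $\nu\ne o$ and $x_o=-rR$. Then $\sum_\nu x_\nu=-R$ and $\sum_\nu x_\nu^2/2\le10R^2$. The factors that depend on the $t_\nu$ combine to
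\[
\prod_\nu e^{((x_\nu+\im Y_\nu)b-\im\omega_\nu)t_\nu}=e^{-\sigma't_o}\prod_{\nu\ne o}e^{-\lambda_\nu(t_o-t_\nu)},
\]
where
\[
\lambda_\nu=\rho'+\im(bY_\nu-\omega_\nu),\qquad\sigma'=\rho'+\im\sum_\nu(\omega_\nu-bY_\nu).
\]

Take $r$ copies of $P$, and conjugate the rates of copy $\nu$ if $\epsilon_\nu=-$. For $\nu\ne o$, make the root of copy $\nu$ a new child of the root of copy $o$. Give it the rate $\lambda_\nu$, and the relation $<$ if $\nu<o$ and $\le$ if $\nu>o$. This is a random pattern $P'$ with at most $4^{j+1}$ nodes. Let $h'$ be the corresponding difference function. By construction,
\[
|\Delta|\le e^{10R^2}\,\Ex\bigl|\widehat{h'}(\sigma')\bigr| .
\]
We always have $|\widehat{h'}(\sigma')|\le2n^{4^{j+1}}\le e^{4L}$. The event that some $|Y_\nu|$ exceeds $5R$ has probability at most $8e^{-25R^2/2}$. Its contribution to the right side is thus at most $8e^{4L-5R^2/2}\le e^{-R^2}/8$. So there is an outcome with all $|Y_\nu|\le5R$ and
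\[
|\widehat{h'}(\sigma')|\ge e^{-11R^2}/8\ge e^{-12R^2}=e^{-L_{j+1}}.
\]
For this outcome, $|\Im\sigma'|\le\rho'+20bR=21\rho'$, and $|\lambda_\nu|\le\rho'+5\rho'+\rho=(M+6)\rho'$. This proves $(*)_{j+1}$.
\end{proof}

\subsection{Finite differences}

Let $\|E\|$ be the number of letter occurrences in an expression $E$, counting both branches of every switch. Put $\Gamma=(2\Lambda^2)^d$.

\begin{lemma}\label{lem:size}
If $E$ is $\Lambda$-balanced and has depth at most $d$, then $\|E\|\le\Gamma\,|E(I)|$ for every $I$.
\end{lemma}

\begin{proof}
We show by induction on $d$ that $\|E\|\le(2\Lambda)^d|E^\circ|$ and $|E^\circ|\le\Lambda^d|E(I)|$. Both inequalities hold for letters and are preserved by concatenation. For $E=\sw ABi$, the first follows from $|A^\circ|+|B^\circ|\le2\Lambda|E^\circ|$, and the second from $|E^\circ|\le\Lambda\min(|A^\circ|,|B^\circ|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:switch}]
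Put $m=4^J$ and $\kappa=22n^{1/J}$. Let $H_j$ be the statistic that Lemma~\ref{lem:sep} gives for $E_j^\circ$ and $F_j^\circ$, and let
\[
\Phi(I)=\prod_{j=1}^s\bigl(H_j(E_j(I))-H_j(F_j(I))\bigr).
\]
Then $|\Phi(\emptyset)|\ge n^{-sC_1^J}$. It suffices to find $I\neq\emptyset$ with $\Phi(I)\neq0$. We identify $I$ with its vector in $\{0,1\}^k$.

\smallskip\noindent\emph{Expanding $\Phi$.}
Let $E$ be one of the given expressions. A letter occurrence of $E$ is \emph{present} at $I$ if it contributes a letter to $E(I)$. This depends only on the indices of the at most $d$ switches that enclose it.

Consider two occurrences that are both present at some $I$. Replace each switch that encloses one of them by the branch containing it. Then keep the part after the first occurrence, up to and including the second. The result is a $\Lambda$-balanced expression $G$ of depth at most $d$, because its switches are unchanged switches of $E$. Whenever both occurrences are present at $I$, their distance in $E(I)$ is $|G(I)|$. In the same way, the position of a single present occurrence has the form $|G(I)|$.

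An embedding of a pattern in $E(I)$ is a map from its nodes to present occurrences of $E$ that respects the letters and the required order. The order of the occurrences does not depend on $I$, and $\|E\|\le\Gamma n$. So $\Phi$ is a sum of at most $X=(2(\Gamma n)^m)^s$ terms of the form
\[
\Theta(I)=\pm\chi(I)\,e^{-\Psi(I)},\qquad\Psi(I)=\sum_\nu\lambda_\nu\,|G_\nu(I)| .
\]
Here $\chi$ has values in $\{0,1\}$ and depends on at most $dms$ indices. Each $\lambda_\nu$ is a rate of slope at most $\kappa$. Each $G_\nu$ is $\Lambda$-balanced and has depth at most $d$. In particular, $|e^{-\Psi}|\le1$, and $\Psi$ is a polynomial of degree at most $d$ on $\{0,1\}^k$.

\smallskip\noindent\emph{The choice of $C$.}
Let $r$ be the least positive even integer with $3\cdot2^{-r}X<n^{-sC_1^J}$. Then $r\le C_2^Js\ln(\Gamma n)$ for an absolute constant $C_2$. Put
\[
B=dms+2d\,16^d\kappa\,\Gamma r^2 .
\]
Since $\ln^2(\Gamma n)\le4J^2(\Gamma n)^{1/J}\le4J^2\Gamma n^{1/J}$, we have $64B\le C^{J+d}s^2\Lambda^{4d}n^{2/J}$ for an absolute constant $C$. With this $C$, the hypothesis gives $k\ge64B\ge r$.

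\smallskip\noindent\emph{One term.}
For $T\subseteq[k]$ write $\Delta_T\Theta=\sum_{I\subseteq T}(-1)^{|I|}\Theta(I)$. Let $T$ be a uniformly random subset of size $r$. We claim that every term satisfies
\begin{equation}\label{eq:diff}
\Ex\,|\Delta_T\Theta|\le3\cdot2^{-r}.
\end{equation}
Give weight $|\lambda_\nu|$ to each letter occurrence of $G_\nu$, and let $W=\sum_\nu|\lambda_\nu|\,\|G_\nu\|$ be the total weight. By Lemma~\ref{lem:size}, $W\le\kappa\Gamma\Re\Psi(I)$ for every $I$. If $W\ge2r\kappa\Gamma$, then $|\Theta|\le e^{-2r}$ everywhere, and~\eqref{eq:diff} follows. So assume $W<2r\kappa\Gamma$.

Let $W_i$ be the total weight of the occurrences enclosed by a switch with index $i$. Then $\sum_iW_i\le dW$. Adding $i$ to $I$ changes $\Psi(I)$ by at most $W_i$ in absolute value. Call $i$ \emph{heavy} if $\chi$ depends on it or if $W_i>16^{-d}/r$, and \emph{light} otherwise. There are at most $B$ heavy indices. The probability that $T$ contains at least $r/2$ of them is at most
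\[
\binom r{r/2}(B/k)^{r/2}\le4^{-r}.
\]
Since $|\Delta_T\Theta|\le2^r$ always holds, this event contributes at most $2^{-r}$ to~\eqref{eq:diff}.

Otherwise $T$ contains more than $r/2$ light indices. Fix a set $I_0$ of heavy indices of $T$, and let $I_1$ range over the sets of light indices of $T$. Then
\[
\Theta(I_0\cup I_1)=\Theta(I_0)\,e^{-z(I_1)},\qquad\text{where } z(I_1)=\Psi(I_0\cup I_1)-\Psi(I_0).
\]
The polynomial $z$ has degree at most $d$, and $|z(I_1)|\le16^{-d}$. The alternating sum over $I_1$ annihilates every polynomial of degree at most $r/2$. In particular, it annihilates the terms of the series for $e^{-z}$ of order at most $r/(2d)$. The rest of the series has absolute value at most $2(16^{-d})^{r/(2d)}=2\cdot4^{-r}$. Summing over the $2^r$ pairs $(I_0,I_1)$ gives $|\Delta_T\Theta|\le2\cdot2^{-r}$. This proves~\eqref{eq:diff}.

\smallskip\noindent\emph{Conclusion.}
Suppose that $\Phi(I)=0$ for all nonempty $I$. Then $\Delta_T\Phi=\Phi(\emptyset)$ for every $T$. Summing~\eqref{eq:diff} over all terms gives
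\[
|\Phi(\emptyset)|\le3\cdot2^{-r}X<n^{-sC_1^J},
\]
which contradicts the lower bound on $|\Phi(\emptyset)|$.
\end{proof}

\end{document}
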